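\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\simplex}{\mathbb{S}}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}

\title{Tight Bounds for Privately Solving Low-Sensitivity Linear Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A basic problem in private optimization is to solve a linear program with $d$ variables and $m$ constraints whose right-hand sides depend on a sensitive dataset, and each change by at most $\Delta$ when one record changes. The goal is a differentially private point that violates every constraint by as little as possible. The known algorithms incur a violation that is linear in $d$, polynomial in $m$, or proportional to $\sqrt{\Delta}$ and dependent on the size of the coefficients. The known lower bound grows like $\Delta\sqrt d$.

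We close this gap. For $m\ge d^2$ and $\delta\le(\eps/d)^2$, the optimal violation under $(\eps,\delta)$-differential privacy is
\[
\Theta\Big(\frac{\Delta}{\eps}\min\big\{\sqrt{d\log m\,\log(1/\delta)},\ d\big\}\Big).
\]
The upper bound makes no assumption on the constraint matrix. The same rate is tight for semidefinite programs, and for linear programs over the simplex in which the whole matrix is private.

The algorithm draws one sample from a log-concave density. We prove its privacy with the Pr\'ekopa--Leindler inequality, by an argument that applies to general convex--concave problems and charges only for the dimension of the variables that are released. The lower bound is a fingerprinting argument with a Dirichlet prior.
\end{abstract}

\section{Introduction}

We ask how accurately a linear program can be solved when its constraints are statistics of a private dataset. Hsu, Roth, Roughgarden, and Ullman~\cite{HRRU14} began the systematic study of private linear programming. They separated \emph{high-sensitivity} programs, where one person can change a coefficient or a constraint arbitrarily, from \emph{low-sensitivity} programs, where one person can change many coefficients but each only slightly. In the second class one can hope to satisfy all of the constraints approximately. We determine how good the approximation can be.

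The simplest version of the problem is the following. A convex body $K\subset\R^d$ and a matrix $A\in\R^{m\times d}$ are public. A dataset $D$ determines a vector $b(D)\in\R^m$, and changing one record changes each entry of $b(D)$ by at most $\Delta$. A differentially private~\cite{DMNS06} algorithm must output a point $x\in K$ for which the \emph{violation}
\[
F_D(x)=\max_{j\in[m]}\,(Ax-b(D))_j
\]
is small. Its \emph{error} is $F_D(x)-\min_K F_D$. If the program is feasible, every constraint holds up to this error. As in~\cite{HRRU14}, a target value for a linear objective can be made part of $K$. These are the \emph{low-sensitivity scalar-private} programs of~\cite{HRRU14}. Han, Topcu, and Pappas~\cite{HTP14} studied the same question as private minimization of a piecewise affine function.

For example, a planner may have to choose $d$ capacities that meet the demand in each of $m$ scenarios, where every demand is an average over the same $n$ customers. Then $\Delta$ is of order $1/n$, one customer affects all of the constraints, and $m$ is typically much larger than $d$.

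There are three standard approaches. Adding noise to $b(D)$ gives error $O(\Delta\sqrt{m\log(1/\delta)}/\eps)$~\cite{DK22,GKM21}. The exponential mechanism~\cite{MT07,HTP14} gives error $O(\Delta d/\eps)$. Private multiplicative weights~\cite{HR10,HRRU14} applies when $K$ is the simplex and the coefficients are bounded, and gives error $\sqrt{\Delta/\eps}$ times logarithmic factors. In the other direction, releasing $d$ means is a special case, so the error must be $\Omega(\Delta\sqrt{d\log(1/\delta)}/\eps)$~\cite{BUV14,SU16}. Already for $m=d^2$ and small $\Delta$, these results leave the dependence on the dimension anywhere between $\sqrt d$ and $d$.

Our first result gives the answer up to a constant factor.

\begin{thm}[Informal version of Corollary~\ref{cor:lp}]\label{thm:intro1}
Let $d$ be large, $m\ge d^2$, $\eps\le1$, and $\delta\le(\eps/d)^2$. The optimal worst-case expected error of an $(\eps,\delta)$-differentially private algorithm for scalar-private linear programs is
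\begin{equation}\label{eq:rate}
\Theta\Big(\frac{\Delta}{\eps}\min\big\{\sqrt{d\log m\,\log(1/\delta)},\ d\big\}\Big).
\end{equation}
\end{thm}

The second term in the minimum is attained by the exponential mechanism. The first is attained by sampling $x\in K$ with density proportional to
\begin{equation}\label{eq:density}
\Big(\sum_{j\in[m]}\exp\big((Ax-b(D))_j/\tau\big)\Big)^{-d/\log m},
\qquad\text{where}\quad \tau=\frac{3\Delta}{\eps}\sqrt{\frac{d\log(1/\delta)}{\log m}}.
\end{equation}
Neither the privacy nor the accuracy of this algorithm depends on the size of the entries of $A$, on its conditioning, or on the diameter of $K$.

\paragraph{The Range of the Parameters.}
The upper bound holds for all $d\ge1$, $m\ge2$, and $\delta\le1/e$. The lower bound holds for all $m\ge2d$, with $\log(m/d)$ in place of $\log m$. So \eqref{eq:rate} is tight whenever $m\ge d^{1+\Omega(1)}$. When $m=\Theta(d)$ and $m\ge 2d$, the factor $\log m$ can be dropped by adding noise to $b(D)$~\cite{GKM21}. Between these two regimes a gap of at most $O(\sqrt{\log d})$ remains, and we do not close it.

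\subsubsection*{Released Variables vs.~Auxiliary Variables}
Many programs have a few variables of interest and a large number of auxiliary ones. In the example above, the planner may need a separate flow for each scenario to express that the capacities suffice, but only wants to publish the capacities. Theorem~\ref{thm:intro1} continues to hold when $d$ counts \emph{only the released variables}. The guarantee is then that the released values can be completed to a solution with small violation. If all of the variables are released, $d$ can be replaced by the rank of $A$.

\subsubsection*{Application to Private Matrices and Semidefinite Programs}
Hsu et al.\ also considered programs over the simplex in which each entry of the matrix has sensitivity $\Delta$. For bounded entries they obtained error $(\Delta\sqrt d/\eps)^{1/2}$, up to logarithmic factors. Our second result gives, up to logarithmic factors, the square of this quantity. It also covers semidefinite constraints.

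\begin{thm}[Informal version of Corollaries~\ref{cor:matrix} and~\ref{cor:sdp}]\label{thm:intro2}
In the range of parameters of Theorem~\ref{thm:intro1}, the optimal error is also given by \eqref{eq:rate} for each of the following problems.
\begin{enumerate}
\item Minimize $\max_j(A(D)x)_j$ over the probability simplex in $\R^d$, where each entry of the $m\times d$ matrix $A(D)$ has sensitivity $\Delta$.
\item Minimize $\lambda_{\max}(\sum_{i\in[d]}x_iA_i-C(D))$ over a convex body, where the $A_i$ are public symmetric $m\times m$ matrices and $C(D)$ has sensitivity $\Delta$ in the operator norm.
\end{enumerate}
\end{thm}

The lower bound for the first problem holds even for entries in $[-1,1]$, provided $\Delta\le\eps/d^2$. Some such restriction is needed. For bounded entries and large $\Delta$, the methods of~\cite{HRRU14,GGP24} that depend only logarithmically on $d$ can beat \eqref{eq:rate}, and our results do not replace them.

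\subsection{Techniques}

All of our algorithms come from one statement about convex--concave problems. In it, $w$ is the full vector of primal variables, $x=\pi(w)$ is the part that is released, and $y$ is a dual variable. The privacy guarantee is zero-concentrated differential privacy (zCDP), which we recall in Section~\ref{sec:dp}.

\begin{defn}\label{def:problem}
A \emph{minimax problem of dimension $d$ and size $\Theta>0$} consists of the following.
\begin{enumerate}
\item Nonempty compact convex sets $W,Y$ in finite-dimensional spaces, and a linear map $\pi$ such that $K=\pi(W)$ has dimension at most $d$.
\item For each dataset $D$, a continuous function $f_D:W\times Y\to\R$ that is convex in $w$ and concave in $y$.
\item Seminorms $\|\cdot\|_W,\|\cdot\|_Y$ such that, for all neighboring $D,D'$, the difference $h=f_{D'}-f_D$ satisfies
\begin{equation}\label{eq:sens}
|h(w,y)-h(w',y')|\le\|w-w'\|_W+\|y-y'\|_Y\qquad\text{for all }w,w'\in W,\ y,y'\in Y.
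\end{equation}
\item Continuous functions $r_W:W\to[0,\Theta_W]$ and $r_Y:Y\to[0,\Theta_Y]$ that are $1$-strongly convex with respect to these seminorms, where $\Theta_W+\Theta_Y\le\Theta$.
\end{enumerate}
Only $f_D$ depends on the dataset. The objective is $F_D(x)=\min_{w\in W:\,\pi(w)=x}\ \max_{y\in Y}f_D(w,y)$, for $x\in K$.
\end{defn}

\begin{thm}[Main Upper Bound]\label{thm:upper}
For every minimax problem of dimension $d\ge1$ and size $\Theta$, and every $\rho>0$, there is a $\rho$-zCDP algorithm $M$ with output in $K$ such that, for every dataset $D$,
\[
\E\big[F_D(M(D))\big]-\min_KF_D\le2\sqrt{d\Theta/\rho}.
\]
For every $\eta\in(0,1)$, the error is at most $\big(3+\frac2d\log\frac1\eta\big)\sqrt{d\Theta/\rho}$ with probability at least $1-\eta$.
\end{thm}

The seminorms measure how the objective \emph{changes} with the data. They need not control the objective itself, and either may be zero. For a scalar-private linear program we take $\|\cdot\|_W=0$, let $Y$ be the simplex over the constraints, and let $r_Y$ be a multiple of the negative entropy. This gives $\Theta=\Delta^2\log m$.

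The next theorem shows that the resulting bound cannot be improved. We set $\log(1/0)=\infty$.

\begin{thm}[Main Lower Bound]\label{thm:lower}
There is an absolute constant $c>0$ for which the following holds. Let $d\ge4096$, $m\ge2d$, $\Delta>0$, $0<\eps\le1$, and $0\le\delta\le(\eps/d)^2$. There are a finite set $\cZ$, an integer $n$, a matrix $A\in\R^{m\times d}$, and a map $b:\cZ^n\to\R^m$ of sensitivity $\Delta$ in $\ell_\infty$, such that $Ax\le b(D)$ has a solution in $[0,1]^d$ for every $D$, and every $(\eps,\delta)$-differentially private $M:\cZ^n\to\R^d$ satisfies
\[
\max_{D\in\cZ^n}\ \E\Big[\max_{j\in[m]}\,(A\,M(D)-b(D))_j\Big]\ \ge\ c\,\frac{\Delta}{\eps}\min\big\{\sqrt{d\log(m/d)\log(1/\delta)},\ d\big\}.
\]
\end{thm}

\subsubsection*{Overview of the Analysis}

Consider a scalar-private linear program. Replace the maximum over the constraints by a softmax $\Phi(x,b)$ at temperature $\tau$, and sample $x$ with density proportional to $e^{-\beta\Phi(x,b)}$. Since $\Phi$ is convex in $x$, the expected error is at most $d/\beta+\tau\log m$.

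The usual analysis of the exponential mechanism bounds the privacy loss by $2\beta\Delta$, which forces error $\Delta d/\eps$. We show that the mechanism is in fact $O(\beta\Delta^2/\tau)$-zCDP. Let $b$ and $b+e$ be neighboring right-hand sides, and let $Z(b)=\int_K e^{-\beta\Phi(x,b)}\,dx$. The R\'enyi divergence of order $\alpha$ between the two output distributions is determined by
\[
\frac{Z(b)^{\alpha-1}}{Z(b+e)^{\alpha}}\int_K \exp\Big(-\beta\big[\alpha\Phi(x,b+e)-(\alpha-1)\Phi(x,b)\big]\Big)\,dx .
\]
The expression in brackets is a linear extrapolation of $\Phi(x,\cdot)$ to the point $b+\alpha e$. The softmax is smooth in $b$, so the integral is at most $Z(b+\alpha e)\cdot\exp(O(\beta\alpha(\alpha-1)\Delta^2/\tau))$. Next, $\Phi$ is \emph{jointly} convex in $(x,b)$, so $Z$ is log-concave by Pr\'ekopa's theorem. This says that $Z(b+\alpha e)Z(b)^{\alpha-1}\le Z(b+e)^\alpha$. Thus the normalizing constants cancel the first-order effect of $e$, and only the second-order term remains. Balancing $\beta$ and $\tau$ gives the upper bound.

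For general minimax problems the extrapolated objective need not be convex--concave. The actual proof therefore avoids it. It establishes a pointwise inequality between the objectives for two neighboring datasets (Lemma~\ref{lem:three}) and passes this directly to the Pr\'ekopa--Leindler inequality (Lemma~\ref{lem:renyi}).

For the lower bound, we split the variables into $k$ blocks of size $B\approx\log(m/d)$. With $2^B$ constraints per block, we can require each block to be close in $\ell_1$ to a histogram with $B$ bins. We draw the underlying distributions from a Dirichlet prior. Conjugacy shows that an accurate output has total correlation $\Omega(kB)$ with the records, once there are at least $B$ of them (Lemma~\ref{lem:acc}). Privacy limits the correlation with one record to about $\sqrt k$ (Lemma~\ref{lem:priv}). So the algorithm needs about $B\sqrt k\approx\sqrt{d\log(m/d)}$ records.

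\subsection{Relationship to Previous Algorithms and Lower Bounds}

Besides the works discussed above, Song, Xue, and Zhang~\cite{SXZ25} extended the multiplicative weights approach to symmetric cone programs. Mu\~noz Medina et al.~\cite{MSVV21} and Benvenuti et al.~\cite{BBDH25} perturb the program so that the constraints hold exactly, and bound the loss in the objective. A separate line of work treats the high-sensitivity model in which each person owns a constraint, and bounds the \emph{number} of violated constraints~\cite{KMMST25,ENNV25,CZ26}. Our results do not concern that model.

The closest technique to our upper bound is the regularized exponential mechanism of Gopi, Lee, and Liu~\cite{GLL22} and of Gopi, Lee, Liu, Shen, and Tian~\cite{GLLST23}. They prove Gaussian privacy when the potentials are strongly convex and their difference is Lipschitz, using isoperimetry and localization. When $Y$ is a point and $\pi$ is the identity, Theorem~\ref{thm:upper} is their bound up to a constant. Their theorem does not yield \eqref{eq:rate} when it is applied to the softmax. The difference of two neighboring softmax objectives has Lipschitz constant proportional to $\Delta/\tau$ times the size of $A$, which again leads to error of order $\sqrt\Delta$. Our analysis uses the curvature of the \emph{dual} regularizer in place of that Lipschitz bound. Smoothing a maximum by dual regularization is due to Nesterov~\cite{Nes05}, and deriving concentration from the Pr\'ekopa--Leindler inequality goes back to Maurey~\cite{Mau91} and Bobkov and Ledoux~\cite{BL00}.

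Algorithms for private Euclidean saddle-point problems release both players' strategies, so their stated rates involve both dimensions~\cite{ZTOH22,BGM23}. Zhang et al.~\cite{ZTOH22} also regularize the dual variable to stabilize the primal one. Lowy and Liu~\cite{LL25} obtain rates that do not depend on the inner dimension for bilevel problems with a smooth, strongly convex lower level. Appendix~\ref{app:erm} records what Theorem~\ref{thm:upper} gives for minimax empirical risk.

Our lower bound uses the fingerprinting method~\cite{BUV14,DSSUV15}. From Steinke and Ullman~\cite{SU17} we take the idea that a concentrated conjugate prior multiplies the correlation forced by accuracy, together with their way of bounding that correlation by privacy. They use Beta priors to prove a lower bound for top-$k$ selection, and we use Dirichlet priors on small histograms. Replicating records to gain the factor $\sqrt{\log(1/\delta)}/\eps$ follows~\cite{SU16}. We give the whole argument.

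\section{Preliminaries}

\subsection{Notational Conventions}
We write $[n]=\{1,\dots,n\}$, and $\log$ is the natural logarithm. The probability simplex in $\R^m$ is $\simplex_m$. Superscripts index blocks and subscripts index records. Integrals over a convex set are taken with respect to Lebesgue measure on its affine hull.

\subsection{Differential Privacy}\label{sec:dp}
Two datasets $D,D'\in\cZ^n$ are \emph{neighbors} if they differ in at most one record. A map has \emph{sensitivity} $\Delta$ in a norm if its values on any two neighbors are at distance at most $\Delta$.

\begin{defn}[\cite{DMNS06,BS16}]
An algorithm $M$ is $(\eps,\delta)$-differentially private if $\Pr[M(D')\in T]\le e^\eps\,\Pr[M(D)\in T]+\delta$ for all neighbors $D,D'$ and all measurable $T$. It is $\rho$-zCDP if, for all neighbors and all $\alpha>1$, the densities $p'$ and $p$ of $M(D')$ and $M(D)$ satisfy
\[
\int (p')^\alpha p^{1-\alpha}\le e^{\alpha(\alpha-1)\rho}.
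\]
\end{defn}

A $\rho$-zCDP algorithm is $(\rho+2\sqrt{\rho\log(1/\delta)},\delta)$-differentially private for every $\delta\in(0,1)$~\cite[Proposition 1.3]{BS16}. We use this in the following form.

\begin{fact}\label{fact:convert}
If $0<\eps\le1$ and $0<\delta\le1/e$, then $\rho$-zCDP with $\rho=\eps^2/(9\log(1/\delta))$ implies $(\eps,\delta)$-differential privacy.
\end{fact}

Applying the definition $g$ times and summing a geometric series gives group privacy.

\begin{fact}\label{fact:group}
If $M$ is $(\eps,\delta)$-differentially private and $D,D'$ differ in at most $g$ records, then $\Pr[M(D')\in T]\le e^{g\eps}\,\Pr[M(D)\in T]+\delta e^{g\eps}/\eps$.
\end{fact}

\subsection{Convex Functions}
A function $r$ on a convex set is \emph{$1$-strongly convex} with respect to a seminorm $\|\cdot\|$ if
\[
r(tu+(1-t)v)\le t\,r(u)+(1-t)\,r(v)-\tfrac12t(1-t)\|u-v\|^2\qquad\text{for all }u,v\text{ and }t\in[0,1].
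\]
We need two standard examples.

\begin{fact}\label{fact:entropy}
The function $\log m+\sum_jy_j\log y_j$ on $\simplex_m$ takes values in $[0,\log m]$ and is $1$-strongly convex with respect to $\ell_1$. The function $\log m+\tr(y\log y)$, on positive semidefinite $m\times m$ matrices of trace one, takes values in $[0,\log m]$ and is $1$-strongly convex with respect to the trace norm.
\end{fact}
\begin{proof}
Only strong convexity needs proof. Let $z=tu+(1-t)v$. In both cases $t\,r(u)+(1-t)r(v)-r(z)=t\,\mathrm{KL}(u\|z)+(1-t)\mathrm{KL}(v\|z)$. Pinsker's inequality $\mathrm{KL}(u\|z)\ge\frac12\|u-z\|_1^2$ holds for vectors and for matrices~\cite{Wat18}. It bounds this sum below by $\frac12\big(t(1-t)^2+(1-t)t^2\big)\|u-v\|_1^2=\frac12t(1-t)\|u-v\|_1^2$.
\end{proof}

\begin{thm}[Pr\'ekopa--Leindler inequality; see~\cite{Gar02}]\label{thm:pl}
Let $t\in(0,1)$, and let $G,H,J:\R^d\to[0,\infty)$ be integrable. If $J(tu+(1-t)v)\ge G(u)^tH(v)^{1-t}$ for all $u,v$, then $\int J\ge(\int G)^t(\int H)^{1-t}$.
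\end{thm}

\subsection{Dirichlet Distributions}
The uniform distribution on $\simplex_B$ is the Dirichlet distribution with all $B$ parameters equal to one. Let $\mathbf u=(1/B,\dots,1/B)$ be its mean.

\begin{lem}\label{lem:dirichlet}
Let $B\ge2$ and let $P$ be uniform on $\simplex_B$. Given $P$, draw $Z_1,\dots,Z_N\in[B]$ independently from $P$, and let $\widehat P$ be their empirical distribution. Then
\[
\widehat P-\E[P\mid Z_1,\dots,Z_N]=\frac{B}{B+N}(\widehat P-\mathbf u)
\qquad\text{and}\qquad
\E\|\widehat P-\mathbf u\|_1\ge\frac12 .
\]
\end{lem}
\begin{proof}
The posterior of $P$ is Dirichlet with parameters $1+N\widehat P(a)$ for $a\in[B]$. Its mean is $(B\mathbf u+N\widehat P)/(B+N)$, which gives the identity. By Jensen's inequality, $\E\|\widehat P-\mathbf u\|_1\ge\E\|P-\mathbf u\|_1$. Each coordinate of $P$ has mean $1/B$ and satisfies $\Pr[P(a)>t]=(1-t)^{B-1}$. Hence
\[
\E\|P-\mathbf u\|_1=2B\int_{1/B}^1(1-t)^{B-1}\,dt=2(1-1/B)^B\ge\frac12. \qedhere
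\]
\end{proof}

\section{Proof of the Main Upper Bound (Theorem~\ref{thm:upper})}

Fix a minimax problem as in Definition~\ref{def:problem}, and parameters $\lambda,\beta>0$. For each dataset $D$ define
\begin{align*}
L_D(w,y)&=f_D(w,y)+\lambda r_W(w)-\lambda r_Y(y),\\
\Psi_D(w)&=\max_{y\in Y}L_D(w,y),\\
\Phi_D(x)&=\min_{w\in W:\ \pi(w)=x}\Psi_D(w).
\end{align*}
By continuity and compactness, the maximum and the minimum are attained, and $\Phi_D$ is bounded and lower semicontinuous on $K$. It is convex, because a maximum of convex functions is convex and partial minimization preserves convexity.

The algorithm $M$ outputs $x\in K$ with density proportional to $e^{-\beta\Phi_D(x)}$. If $K$ is a single point there is nothing to prove, so we assume that it is not.

\subsection{Privacy via the Pr\'ekopa--Leindler Inequality}

We first give a condition on two potentials that bounds the R\'enyi divergence between their Gibbs distributions.

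\begin{lem}\label{lem:renyi}
Let $U,U':K\to\R$ be bounded and measurable, and let $p,p'$ be the probability densities on $K$ proportional to $e^{-U},e^{-U'}$. Let $\alpha>1$ and $t=1/\alpha$. Suppose that for all $u,v\in K$,
\begin{equation}\label{eq:three}
U'(tu+(1-t)v)\le U'(u)+(1-t)\Big(U(v)-U(u)+\frac\rho t\Big).
\end{equation}
Then $\int (p')^\alpha p^{1-\alpha}\le e^{\alpha(\alpha-1)\rho}$.
\end{lem}
\begin{proof}
Define functions on the affine hull of $K$, equal to zero outside $K$, by
\[
G=e^{-\alpha U'+(\alpha-1)U},\qquad H=e^{-U},\qquad J=e^{(\alpha-1)\rho}\,e^{-U'} .
\]
For $u,v\in K$ we have $G(u)^tH(v)^{1-t}=\exp\big(-U'(u)+(1-t)U(u)-(1-t)U(v)\big)$. Since $(1-t)/t=\alpha-1$, inequality \eqref{eq:three} says that this is at most $J(tu+(1-t)v)$. If $u$ or $v$ is outside $K$, the same inequality is trivial.

Write $Z=\int_Ke^{-U}$ and $Z'=\int_Ke^{-U'}$. Theorem~\ref{thm:pl} gives $e^{(\alpha-1)\rho}Z'\ge(\int G)^tZ^{1-t}$. Raising both sides to the power $\alpha$ and rearranging,
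\[
\int (p')^\alpha p^{1-\alpha}=\frac{Z^{\alpha-1}}{(Z')^\alpha}\int G\le e^{\alpha(\alpha-1)\rho}. \qedhere
\]
\end{proof}

Now we verify the condition for our potentials. This is the only place where we use the sensitivity bound \eqref{eq:sens}.

\begin{lem}\label{lem:three}
Let $D,D'$ be neighbors. For all $u,v\in K$ and $t\in(0,1)$,
\[
\Phi_{D'}(tu+(1-t)v)\le\Phi_{D'}(u)+(1-t)\Big(\Phi_D(v)-\Phi_D(u)+\frac1{\lambda t}\Big).
\]
\end{lem}
\begin{proof}
Write $L,\Psi,\Phi$ for the functions of $D$ and $L',\Psi',\Phi'$ for those of $D'$. Note that $L'-L=f_{D'}-f_D=h$.

We first prove the inequality for $\Psi$. Let $w_1,w_0\in W$ and $w_t=tw_1+(1-t)w_0$. Let $y_t$ maximize $L'(w_t,\cdot)$, and let $y_1$ maximize $L(w_1,\cdot)$. Put
\[
\sigma_W=\|w_1-w_0\|_W,\qquad \sigma_Y=\|y_t-y_1\|_Y .
\]
Strong convexity of $L'(\cdot,y_t)$ gives
\begin{equation}\label{eq:cvx}
\Psi'(w_t)=L'(w_t,y_t)\le tL'(w_1,y_t)+(1-t)L'(w_0,y_t)-\tfrac\lambda2t(1-t)\sigma_W^2 .
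\end{equation}
Strong concavity of $L'(w_1,\cdot)$ gives
\begin{equation}\label{eq:ccv}
\Psi'(w_1)\ge L'(w_1,ty_t+(1-t)y_1)\ge tL'(w_1,y_t)+(1-t)L'(w_1,y_1)+\tfrac\lambda2t(1-t)\sigma_Y^2 .
\end{equation}
When we subtract \eqref{eq:ccv} from \eqref{eq:cvx}, the terms $tL'(w_1,y_t)$ cancel, leaving
\[
\Psi'(w_t)-\Psi'(w_1)\le(1-t)\Big(L'(w_0,y_t)-L'(w_1,y_1)-\tfrac{\lambda t}2(\sigma_W^2+\sigma_Y^2)\Big).
\]
We have $L(w_0,y_t)\le\Psi(w_0)$ and $L(w_1,y_1)=\Psi(w_1)$. Together with \eqref{eq:sens}, this gives
\begin{align*}
L'(w_0,y_t)-L'(w_1,y_1)&=L(w_0,y_t)-L(w_1,y_1)+h(w_0,y_t)-h(w_1,y_1)\\
&\le\Psi(w_0)-\Psi(w_1)+\sigma_W+\sigma_Y .
\end{align*}
Every real $\sigma$ satisfies $\sigma-\frac{\lambda t}2\sigma^2\le\frac1{2\lambda t}$. Applying this to $\sigma_W$ and to $\sigma_Y$, we obtain
\begin{equation}\label{eq:psi}
\Psi'(w_t)\le\Psi'(w_1)+(1-t)\Big(\Psi(w_0)-\Psi(w_1)+\frac1{\lambda t}\Big).
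\end{equation}

To pass to $\Phi$, choose $w_1$ with $\pi(w_1)=u$ and $\Psi'(w_1)=\Phi'(u)$, and choose $w_0$ with $\pi(w_0)=v$ and $\Psi(w_0)=\Phi(v)$. Then $\pi(w_t)=tu+(1-t)v$, so $\Phi'(tu+(1-t)v)\le\Psi'(w_t)$. Also $\Psi(w_1)\ge\Phi(u)$. Substituting these into \eqref{eq:psi} proves the lemma.
\end{proof}

\subsection{Accuracy via Convexity}

The following bound on log-concave sampling is standard. We include the short proof.

\begin{lem}\label{lem:utility}
Let $K$ be a compact convex set of dimension at most $d$. Let $U:K\to\R$ be convex and bounded, with minimum value $0$. If $X$ has density proportional to $e^{-U}$, then $\E[U(X)]\le d$, and $\Pr[U(X)>2d+2\log(1/\eta)]\le\eta$ for all $\eta\in(0,1)$.
\end{lem}
\begin{proof}
Let $U(x_*)=0$ and $s\in(0,1)$. By convexity, $U(x_*+s(x-x_*))\le sU(x)$. A change of variables therefore gives
\[
\int_Ke^{-sU(x)}\,dx\le\int_Ke^{-U(x_*+s(x-x_*))}\,dx\le s^{-d}\int_Ke^{-U(x)}\,dx .
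\]
That is, $\E[e^{(1-s)U(X)}]\le s^{-d}$. By Jensen's inequality, $\E[U(X)]\le d\log(1/s)/(1-s)$, which tends to $d$ as $s\to1$. The tail bound follows from Markov's inequality with $s=1/2$.
\end{proof}

\subsection{Putting it Together}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Set $\lambda=\sqrt{d/(\rho\Theta)}$ and $\beta=\rho\lambda$. Multiplying the inequality of Lemma~\ref{lem:three} by $\beta$ gives \eqref{eq:three} for $U=\beta\Phi_D$ and $U'=\beta\Phi_{D'}$, for every $t\in(0,1)$. By Lemma~\ref{lem:renyi}, $M$ is $\rho$-zCDP.

The ranges of the regularizers give $F_D-\lambda\Theta_Y\le\Phi_D\le F_D+\lambda\Theta_W$ on $K$. Hence
\[
F_D(x)-\min_KF_D\le\Phi_D(x)-\min_K\Phi_D+\lambda\Theta .
\]
Apply Lemma~\ref{lem:utility} to $\beta(\Phi_D-\min_K\Phi_D)$. Both claims follow, since $d/\beta=\lambda\Theta=\sqrt{d\Theta/\rho}$.
\end{proof}

\section{Proof of the Main Lower Bound (Theorem~\ref{thm:lower})}\label{sec:lower}

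Throughout this section $d,m,\Delta,\eps,\delta$ are as in the theorem. Define
\[
\ell=\min\Big\{\log\frac1\delta,\ \frac d{1024}\Big\},\qquad
B=\min\Big\{\max\Big\{2,\Big\lfloor\log_2\frac md\Big\rfloor\Big\},\ \Big\lfloor\frac d{512\,\ell}\Big\rfloor\Big\},\qquad
k=\Big\lfloor\frac dB\Big\rfloor .
\]
The hypotheses imply $\ell\ge4$ and $B\ge2$. They also imply $k\ge d/(2B)\ge256\,\ell$ and $k2^B\le m$. (For the last inequality, use $m\ge2d$ when $B=2$, and $2^B\le m/d$ otherwise.) Next define
\[
N=\Big\lfloor\frac{B}{32}\sqrt{\frac k\ell}\Big\rfloor,\qquad g=\Big\lfloor\frac{\ell}{4\eps}\Big\rfloor,\qquad n=gN .
\]
The arguments of both floors are at least one. Therefore
\begin{equation}\label{eq:n}
\frac{B\sqrt{k\ell}}{512\,\eps}\le n\le\frac{B\sqrt{k\ell}}{128\,\eps}\le\frac d\eps .
\end{equation}

A record is a vector $z=(z^1,\dots,z^k)\in\cZ=[B]^k$. For a dataset $D\in\cZ^n$, let $\widehat P^j\in\simplex_B$ be the empirical distribution of the $j$th coordinates of its records. Divide the first $kB$ variables into blocks $x^1,\dots,x^k\in\R^B$. The other variables do not appear in the program. The constraints are
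\begin{equation}\label{eq:hard}
\frac{n\Delta}2\ip{\sigma}{x^j}\le\frac{n\Delta}2\ip{\sigma}{\widehat P^j}\qquad\text{for all }j\in[k]\text{ and }\sigma\in\{\pm1\}^B,
\end{equation}
with some repeated so that there are exactly $m$. Changing one record changes $\ip{\sigma}{\widehat P^j}$ by at most $2/n$, so the sensitivity is at most $\Delta$. The point with $x^j=\widehat P^j$ for all $j$ is feasible, and the violation of any $x$ is
\begin{equation}\label{eq:viol}
\frac{n\Delta}2\max_{j\in[k]}\|x^j-\widehat P^j\|_1 .
\end{equation}

Fix an $(\eps,\delta)$-differentially private algorithm $M$. Let $P^1,\dots,P^k$ be independent and uniform on $\simplex_B$. Given $P$, draw $Z_i^j\sim P^j$ independently for $i\in[N]$ and $j\in[k]$. Let $D$ contain $g$ copies of each of the records $Z_1,\dots,Z_N$, and let $X=M(D)$. Let $S^j\in\{\pm1\}^B$ be the vector of signs of $X^j-\mathbf u$, with zero counted as positive. We will bound the expectations of
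\[
T_i=\sum_{j\in[k]}\Big(S^j(Z_i^j)-\ip{S^j}{P^j}\Big),\qquad i\in[N],
\]
from both sides.

\subsection{Upper Bound via Privacy}

\begin{lem}\label{lem:priv}
For every $i\in[N]$, $\E[T_i]\le2\sqrt{k\ell}$.
\end{lem}
\begin{proof}
Let $\widetilde D$ be obtained from $D$ by replacing the $g$ copies of $Z_i$ with $g$ copies of a fresh record drawn from $P$. Define $\widetilde S$ from $M(\widetilde D)$ in the same way as $S$, and put $\widetilde T=\sum_j\big(\widetilde S^j(Z_i^j)-\ip{\widetilde S^j}{P^j}\big)$.

Given $P$ and $\widetilde S$, the $k$ terms of $\widetilde T$ are independent, have mean zero, and each lie in an interval of length $2$. By Hoeffding's inequality, $\Pr[\widetilde T>t]\le e^{-t^2/(2k)}$ for $t\ge0$.

We have $g\eps\le\ell/4$. Since $\ell\le\log(1/\delta)$ and $\delta\le(\eps/d)^2$, we also have $\delta e^{g\eps}/\eps\le\delta^{3/4}/\eps\le1/d$. Condition on $P$ and on all of the records, including the fresh one. Then $T_i$ and $\widetilde T$ are the same fixed function applied to $M(D)$ and to $M(\widetilde D)$. Applying Fact~\ref{fact:group} and averaging gives
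\[
\Pr[T_i>t]\le e^{\ell/4-t^2/(2k)}+1/d .
\]
Let $t_0=\sqrt{k\ell/2}$, so that $e^{\ell/4-(t_0+s)^2/(2k)}\le e^{-s^2/(2k)}$ for $s\ge0$. Since $T_i\le2k$,
\[
\E[T_i]\le\int_0^{2k}\Pr[T_i>t]\,dt\le t_0+\int_0^\infty e^{-s^2/(2k)}\,ds+\frac{2k}d\le\sqrt{\frac{k\ell}2}+\sqrt{\frac{\pi k}2}+1 .
\]
This is at most $2\sqrt{k\ell}$, because $\ell\ge4$.
\end{proof}

\subsection{Lower Bound via Accuracy}

\begin{lem}\label{lem:acc}
If $\E\big[\max_j\|X^j-\widehat P^j\|_1\big]\le1/8$, then
\[
\frac1N\sum_{i\in[N]}\E[T_i]\ge\frac{kB}{4(B+N)} .
\]
\end{lem}
\begin{proof}
Replicating the records does not change the empirical distributions, so $\frac1N\sum_iT_i=\sum_j\ip{S^j}{\widehat P^j-P^j}$. Given the records, $S$ is independent of $P$. The blocks are independent of one another, so Lemma~\ref{lem:dirichlet} gives
\[
\frac1N\sum_{i\in[N]}\E[T_i]=\frac B{B+N}\sum_{j\in[k]}\E\ip{S^j}{\widehat P^j-\mathbf u}.
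\]
By the definition of $S^j$ and the triangle inequality,
\[
\ip{S^j}{\widehat P^j-\mathbf u}=\|X^j-\mathbf u\|_1+\ip{S^j}{\widehat P^j-X^j}\ge\|\widehat P^j-\mathbf u\|_1-2\|X^j-\widehat P^j\|_1 .
\]
By Lemma~\ref{lem:dirichlet} and the hypothesis, the right side has expectation at least $\frac12-\frac14$.
\end{proof}

\subsection{Putting it Together}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
If the hypothesis of Lemma~\ref{lem:acc} held, then Lemmas~\ref{lem:priv} and~\ref{lem:acc} would give $B+N\ge\frac18B\sqrt{k/\ell}$. But $k\ge256\,\ell$ and the choice of $N$ give $B+N\le(\frac1{16}+\frac1{32})B\sqrt{k/\ell}$, a contradiction. So the hypothesis fails. By \eqref{eq:viol} and \eqref{eq:n}, the expected violation on some dataset is at least
\[
\frac{n\Delta}{16}\ge\frac{\Delta}{8192\,\eps}\,B\sqrt{k\ell}\ge\frac{\Delta}{8192\,\eps}\sqrt{\frac{dB\ell}2}.
\]
Finally, $\log_2(m/d)\ge1$, so the definitions of $B$ and $\ell$ give
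\[
B\ell\ge\frac12\min\Big\{\ell\log_2\frac md,\ \frac d{512}\Big\}\ge\frac12\min\Big\{\log\frac1\delta\,\log\frac md,\ \frac d{1024}\Big\}. \qedhere
\]
\end{proof}

\section{Using our Bounds}

We now derive Theorems~\ref{thm:intro1} and~\ref{thm:intro2}. Let $0<\eps\le1$, $0\le\delta\le1/e$, and $m\ge2$, and write
\[
\mathcal E(d,m)=\frac\Delta\eps\min\big\{\sqrt{d\log m\,\log(1/\delta)},\ d\big\}.
\]
We say that the parameters are in the \emph{tight range} if $d\ge4096$, $m\ge d^2$, and $\delta\le(\eps/d)^2$. In that range $\log(m/d)\ge\frac12\log m$.

Two upper bounds are used in every application. First, for $\delta>0$, Theorem~\ref{thm:upper} and Fact~\ref{fact:convert} give an $(\eps,\delta)$-differentially private algorithm with expected error at most
\begin{equation}\label{eq:approx}
\frac6\eps\sqrt{d\,\Theta\log(1/\delta)} .
\end{equation}
Second, suppose $|f_D-f_{D'}|\le\Delta$ everywhere, for all neighbors. Then $|F_D-F_{D'}|\le\Delta$, so sampling with density proportional to $e^{-\eps F_D/(2\Delta)}$ is $(\eps,0)$-differentially private~\cite{MT07}. By Lemma~\ref{lem:utility}, its expected error is at most
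\begin{equation}\label{eq:pure}
2\Delta d/\eps .
\end{equation}

\subsection{Application to Linear Programs}

\begin{cor}\label{cor:lp}
Let $W\subset\R^p$ be nonempty, compact, and convex, and let $\pi:\R^p\to\R^d$ be linear. Let $A\in\R^{m\times p}$, and let $b(D)$ have sensitivity $\Delta$ in $\ell_\infty$. For $x\in\pi(W)$ define
\[
F_D(x)=\min_{w\in W:\ \pi(w)=x}\ \max_{j\in[m]}\,(Aw-b(D))_j .
\]
There is an $(\eps,\delta)$-differentially private algorithm that minimizes $F_D$ with expected error at most $6\,\mathcal E(d,m)$ on every dataset. In the tight range, there is an instance with $p=d$ and $\pi$ the identity on which every $(\eps,\delta)$-differentially private algorithm has worst-case expected error $\Omega(\mathcal E(d,m))$.
\end{cor}
\begin{proof}
Take $Y=\simplex_m$ and $f_D(w,y)=\ip{y}{Aw-b(D)}$. For neighbors, $h(w,y)=\ip{y}{b(D)-b(D')}$. Hence $|h|\le\Delta$, and \eqref{eq:sens} holds with $\|\cdot\|_W=0$ and $\|\cdot\|_Y=\Delta\|\cdot\|_1$. Take $r_W=0$ and $r_Y(y)=\Delta^2(\log m+\sum_jy_j\log y_j)$. By Fact~\ref{fact:entropy} the problem has size $\Theta=\Delta^2\log m$. The upper bound is the better of \eqref{eq:approx} and \eqref{eq:pure}.

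The lower bound is Theorem~\ref{thm:lower} with $W=[0,1]^d$. By \eqref{eq:viol}, the minimum violation in that instance is zero, so the error equals the violation.
\end{proof}

To replace $d$ by the rank of $A$, take $\pi=A$ and output any $w\in W$ with $Aw=x$.

When $\pi$ is the identity, the maximum over $y$ has the closed form $\Phi_D(x)=\tau\log\big(\frac1m\sum_je^{(Ax-b(D))_j/\tau}\big)$ with $\tau=\lambda\Delta^2$. Our parameters satisfy $\beta\tau=d/\log m$, so the algorithm samples from \eqref{eq:density}. This density is log-concave and can be evaluated, up to normalization, in $O(md)$ arithmetic operations. General polynomial-time log-concave samplers therefore apply~\cite{LV06}. Our theorems are stated for exact sampling. A sampler with total variation error $\eta$ increases $\delta$ by at most $(1+e^\eps)\eta$, and increases the probability of any failure event by at most $\eta$.

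\begin{cor}\label{cor:matrix}
Suppose that each entry of $A(D)\in\R^{m\times d}$ has sensitivity $\Delta$. There is an $(\eps,\delta)$-differentially private algorithm that minimizes $\max_j(A(D)x)_j$ over $x\in\simplex_d$ with expected error at most $6\,\mathcal E(d,md)$. In the tight range this is $O(\mathcal E(d,m))$, and there is an instance that requires error $\Omega(\mathcal E(d,m))$. If $\Delta\le\eps/d^2$, the entries of that instance lie in $[-1,1]$.
\end{cor}
\begin{proof}
Take $W=\simplex_d$, $Y=\simplex_m$, and $f_D(x,y)=\ip{y}{A(D)x}$. For neighbors, $h(x,y)=\ip{y}{Ex}$, where every entry of $E$ has magnitude at most $\Delta$. Hence $|h|\le\Delta$, and \eqref{eq:sens} holds with both seminorms equal to $\Delta\|\cdot\|_1$. Using the entropy on both sides gives $\Theta=\Delta^2\log(md)$. Now apply \eqref{eq:approx} and \eqref{eq:pure}.

For the lower bound, let $A$ and $b$ be the instance \eqref{eq:hard}, and put $\widetilde A(D)=kA-b(D)\mathbf 1^{\top}$. Each entry has sensitivity $\Delta$. For $v\in\simplex_d$ we have $\widetilde A(D)v=A(kv)-b(D)$. The point with blocks $v^j=\widehat P^j/k$ and all other coordinates zero lies in $\simplex_d$ and has violation zero. So an algorithm for $\widetilde A$ gives one for \eqref{eq:hard} with the same error, and Theorem~\ref{thm:lower} applies. By \eqref{eq:n}, the entries of $\widetilde A(D)$ have magnitude at most $(k+1)n\Delta/2\le d^2\Delta/\eps$.
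\end{proof}

\subsection{Application to Semidefinite Programs}

\begin{cor}\label{cor:sdp}
Let $K\subset\R^d$ be a convex body, and let $A_1,\dots,A_d$ be symmetric $m\times m$ matrices. Let $C(D)$ be a symmetric $m\times m$ matrix with sensitivity $\Delta$ in the operator norm. There is an $(\eps,\delta)$-differentially private algorithm that minimizes $\lambda_{\max}(\sum_ix_iA_i-C(D))$ over $K$ with expected error at most $6\,\mathcal E(d,m)$. In the tight range, there is an instance that requires error $\Omega(\mathcal E(d,m))$.
\end{cor}
\begin{proof}
Let $Y$ be the set of positive semidefinite matrices of trace one, and let $f_D(x,y)=\tr\big(y(\sum_ix_iA_i-C(D))\big)$. Its maximum over $Y$ is the largest eigenvalue. The trace norm is dual to the operator norm. Hence $|h|\le\Delta$, and \eqref{eq:sens} holds with $\|\cdot\|_W=0$ and $\|\cdot\|_Y$ equal to $\Delta$ times the trace norm. The matrix part of Fact~\ref{fact:entropy} gives $\Theta=\Delta^2\log m$, and we apply \eqref{eq:approx} and \eqref{eq:pure}. The lower bound follows from Corollary~\ref{cor:lp} by taking diagonal matrices.
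\end{proof}

\appendix
\section{Minimax Empirical Risk Minimization}\label{app:erm}

Theorem~\ref{thm:upper} also applies to nonlinear and nonsmooth objectives. We give two examples. In both, $D=(z_1,\dots,z_n)$, $0<\eps\le1$, and $0<\delta\le1/e$.

\begin{cor}
Let $K\subset\R^d$ be a compact convex set of Euclidean diameter at most $R$.
\begin{enumerate}
\item Let $Y$ be a compact convex set of diameter at most $R$, in a Euclidean space of any finite dimension. Let $\varphi(x,y;z)$ be convex in $x$, concave in $y$, and $G$-Lipschitz in each. Then $\max_{y\in Y}\frac1n\sum_i\varphi(x,y;z_i)$ can be minimized over $K$ under $(\eps,\delta)$-differential privacy with expected error at most
\[
\frac{12\,GR\sqrt{d\log(1/\delta)}}{n\eps}.
\]
\item Let $\varphi_1,\dots,\varphi_m$ be losses with values in $[0,1]$ that are convex and $G$-Lipschitz in $x$. Then $\max_j\frac1n\sum_i\varphi_j(x;z_i)$ can be minimized over $K$ under $(\eps,\delta)$-differential privacy with expected error at most
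\[
\frac{6\sqrt{d\,(2G^2R^2+\log m)\log(1/\delta)}}{n\eps}.
\]
\end{enumerate}
\end{cor}
\begin{proof}
In the first case \eqref{eq:sens} holds with both seminorms equal to $\frac{2G}n\|\cdot\|_2$. On each side, use half the squared distance in this seminorm to a fixed point of the set. This gives $\Theta=(2GR/n)^2$.

In the second case take $Y=\simplex_m$ and $f_D(x,y)=\sum_jy_j\cdot\frac1n\sum_i\varphi_j(x;z_i)$. Changing one record changes each of the $m$ averages by a function that is bounded by $1/n$ and is $(2G/n)$-Lipschitz. So \eqref{eq:sens} holds with $\|\cdot\|_W=\frac{2G}n\|\cdot\|_2$ and $\|\cdot\|_Y=\frac1n\|\cdot\|_1$. The squared distance on $K$ and the entropy on $Y$ give $\Theta=(2G^2R^2+\log m)/n^2$.

In both cases, apply \eqref{eq:approx}.
\end{proof}

The first bound has the same order as the optimal rate for ordinary convex empirical risk minimization in dimension $d$~\cite{BST14,SU16}. So the inner maximization costs only a constant factor, whatever its dimension.

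\end{document}
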